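\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\nt}[1]{\|#1\|_{\mathbb{T}}}
\begin{document}

\title{Normal Numbers and Fourier Decay in Self-Similar Sets:\\ The Badly Approximable Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the middle-third Cantor set contains badly approximable numbers that are normal to every base other than the powers of $3$, and that such numbers form a set of Hausdorff dimension $\log 2/\log 3$. A corresponding statement holds for every self-similar subset of $\R$. It follows from a Fourier estimate for measures on the badly approximable points of the set. The same estimate extends the Salem--Zygmund theorem on sets of uniqueness to these points.
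\end{abstract}

\section{Introduction}
\subsection{Diophantine approximation on self-similar sets}
A real number $s$ is \textbf{badly approximable} if there is a $c>0$ such that
\[\left|s-\frac pq\right|\geq \frac{c}{q^2}\quad\text{for every rational number }\frac pq.\]
Equivalently, $s$ is irrational and has bounded partial quotients. We write $\Bad$ for the set of such numbers.

By an \textbf{iterated function system} (IFS) we mean a finite family $\Phi$ of maps
\[\varphi_i(s)=r_is+d_i,\qquad 0<|r_i|<1,\qquad 1\leq i\leq \ell,\]
without a common fixed point. Its \textbf{self-similar set} is the nonempty compact set $K$ satisfying $K=\bigcup_i\varphi_i(K)$. Each probability vector $(p_i)$ with positive entries determines a \textbf{self-similar measure} $\sigma=\sum_ip_i\,\varphi_i\sigma$ on $K$. The middle-third Cantor set arises from the maps $s/3$ and $(s+2)/3$.

Kleinbock and Weiss \cite{KW} and Kristensen, Thorn, and Velani \cite{KTV} show that $K\cap\Bad$ has the same Hausdorff dimension as $K$ under the open set condition. Fishman \cite{Fishman} obtains this from Schmidt's game. In the sense of measure, however, $K\cap\Bad$ is small. Einsiedler, Fishman, and Shapira \cite{EFS} prove that it is null for the Cantor measure, and Simmons and Weiss \cite{SW} extend this to other self-similar measures by studying a random walk on the space of lattices. B\'enard, He, and Zhang \cite{BHZ} prove that this walk equidistributes at an exponential rate, and deduce Khintchine's theorem for all self-similar measures on $\R$.

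\subsection{Normal numbers}
A number $s$ is \textbf{normal to base $b$} if the sequence $(b^ns)$ is uniformly distributed modulo $1$. Consider the following three properties of a real number:
\begin{enumerate}
\item[(a)] it lies in the middle-third Cantor set;
\item[(b)] it is badly approximable;
\item[(c)] it is normal to base $2$.
\end{enumerate}
Any two of them are known to be compatible. We have just seen this for (a) and (b). For (a) and (c), it is a theorem of Cassels \cite{Cassels} and Schmidt \cite{Schmidt}. For (b) and (c), it follows from Kaufman's construction \cite{Kaufman} of measures on $\Bad$ with polynomial Fourier decay, together with the criterion of Davenport, Erd\H{o}s, and LeVeque \cite{DEL}. Kaufman's result is extended in \cite{QR,JS}. Hochman and Shmerkin \cite{HS} give a common dynamical treatment of the last two pairs, and Algom, Baker, and Shmerkin \cite{ABS} treat general self-similar measures.

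None of these arguments yields all three properties. The measure used by Cassels gives no mass to $\Bad$, and a measure with Fourier decay gives no mass to the Cantor set. Schmidt's game points the other way: the numbers that are normal to \emph{no} base are winning on the Cantor set \cite{BBFKW}.

Bugeaud \cite[Problem 10.37]{Bugeaud} poses the three-property problem with Liouville numbers in place of badly approximable numbers. It has recently been solved; see Becher, Bugeaud, and Lew Deveali \cite{BBL}. There the Diophantine condition is enforced by placing blocks of zeros at positions fixed in advance, and the remaining ternary digits are independent. Bad approximability imposes a condition at every scale, and that condition depends on all of the preceding digits. To our knowledge, it was not known whether a number satisfying (a), (b), and (c) exists.

\subsection{Fourier decay and sets of uniqueness}
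A probability measure $\mu$ on $\R$ is a \textbf{Rajchman measure} if $\hat\mu(\xi)\to0$ as $|\xi|\to\infty$. A set has \textbf{positive Fourier dimension} if it supports a probability measure with $|\hat\mu(\xi)|\lesssim|\xi|^{-c}$ for some $c>0$. A set is a \textbf{set of uniqueness} if the only trigonometric series converging to zero off its image in $\R/\Z$ is the zero series. Such a set cannot contain the support of a Rajchman measure \cite{KL}.

Recall that a \textbf{Pisot number} is a real algebraic integer $\theta>1$ whose other conjugates have modulus less than $1$. Salem and Zygmund \cite{SZ} show that the central Cantor set with ratio $r<1/2$ is a set of uniqueness exactly when $1/r$ is a Pisot number. Say that an IFS with positive ratios is of \textbf{Pisot type} if $r_i=\theta^{-n_i}$ for a Pisot number $\theta$ and positive integers $n_i$ with greatest common divisor $1$, and if all $d_i$ lie in $\Q(\theta)$ after an affine change of variable. By work of Li and Sahlsten \cite{LS} and Br\'emont \cite{Bremont}, the self-similar measures of every other IFS with positive ratios are Rajchman. Varj\'u and Yu \cite{VY} complete the picture: for positive ratios, $K$ is a set of uniqueness if and only if it is Lebesgue-null and $\Phi$ is of Pisot type. The measures in these results give no mass to $\Bad$.

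\subsection{Badly approximable points of self-similar sets}
Our first result is that (a), (b), and (c) are compatible.

\begin{theorem}\label{thm:cantor}
The set of badly approximable numbers in the middle-third Cantor set that are normal to every integer base that is not a power of $3$ has Hausdorff dimension $\log2/\log3$.
\end{theorem}

This is a special case of the next theorem, in which no separation condition is assumed. Call an integer $b\geq2$ \textbf{nonresonant} for $\Phi$ if $\log|r_i|/\log b$ is irrational for some $i$.

\begin{theorem}\label{thm:normal}
Let $K$ be the self-similar set of an IFS $\Phi$. The set of numbers in $K\cap\Bad$ that are normal to every nonresonant base has Hausdorff dimension $\dim_HK$.
\end{theorem}

We also obtain a Salem--Zygmund theorem for badly approximable points.

\begin{theorem}\label{thm:rajchman}
Suppose that $\Phi$ has positive ratios. If $\Phi$ is not of Pisot type, then a compact subset of $K\cap\Bad$ supports a Rajchman measure. Consequently, if $K$ is Lebesgue-null, then $K\cap\Bad$ is a set of uniqueness if and only if $K$ is.
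\end{theorem}

When the ratios are equal, the underlying estimate has the same form as the classical bound for the self-similar measure itself.

\begin{theorem}\label{thm:homogeneous}
Suppose that $r_i=r\in(0,1)$ for all $i$. There are constants $c,C>0$ and a probability measure $\mu$ on a compact subset of $K\cap\Bad$ such that
\begin{equation}\label{eq:homogeneous}
|\hat\mu(\xi)|\leq C\exp\Big(-c\sum_{n\geq0}\max_{i,j}\nt{(d_i-d_j)r^n\xi}^2\Big)\quad\text{for all }\xi\in\R,
\end{equation}
where $\nt{\cdot}$ is the distance to the nearest integer. In particular, there is a set $\mathcal E\subset(0,1)$ of Hausdorff dimension zero, independent of $\Phi$, such that $K\cap\Bad$ has positive Fourier dimension whenever $r\notin\mathcal E$.
\end{theorem}

\begin{remark}
The restriction on the base cannot be dropped, since no point of the Cantor set is normal to base $3$. The set $\mathcal E$ cannot be dropped either, by the theorem of Salem and Zygmund.
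\end{remark}

\begin{remark}
Theorem \ref{thm:homogeneous} also gives information about unequal ratios. If $\varphi_i$ and $\varphi_j$ have distinct fixed points and $r_ir_j\in(0,1)\setminus\mathcal E$, then applying it to $\{\varphi_i\circ\varphi_j,\varphi_j\circ\varphi_i\}$ shows that $K\cap\Bad$ has positive Fourier dimension.
\end{remark}

\begin{remark}
The partial quotients are uniformly bounded on the support of each of our measures. The bound depends on the constants in \cite{BHZ}, and we do not compute it.
\end{remark}

\section{Notation}\label{sec:notation}
We write $e(y)=e^{2\pi iy}$ and $\hat\mu(\xi)=\int e(-\xi s)\,d\mu(s)$.

Unless stated otherwise, $\Phi$ has positive ratios and $\sigma$ is one of its self-similar measures. We fix $\gamma\in(0,1]$ for which $\sigma$ satisfies the ball condition
\begin{equation}\label{eq:ball}
\sigma(J)\lesssim|J|^\gamma\quad\text{for all intervals }J.
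\end{equation}
Such a $\gamma$ always exists \cite[Proposition 2.2]{FL}. We also fix a compact interval $I\ni0$ with $\varphi_i(I)\subset I$ for all $i$. For a word $w=i_1\cdots i_n$ we write
\[\varphi_w(s)=\varphi_{i_1}\circ\cdots\circ\varphi_{i_n}(s)=r_ws+d_w,\qquad p_w=p_{i_1}\cdots p_{i_n}.\]
Then $K\subset I$ and $d_w\in I$.

Let $X=\SL_2(\R)/\SL_2(\Z)$ be the space of unimodular lattices in $\R^2$, let $m$ be its invariant probability measure, and let $o=\Z^2$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $m$. Put
\[a(t)=\begin{pmatrix}t^{1/2}&0\\0&t^{-1/2}\end{pmatrix},\qquad u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad \bar u(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix}.\]
We give $X$ the metric induced by a right-invariant Riemannian metric on $\SL_2(\R)$, so that $x\mapsto gx$ has Lipschitz constant $O(\|g\|^2)$. The length of a shortest nonzero vector of $x$ is denoted by $\sys(x)$. The function $\log\sys$ is Lipschitz, $m\{\sys\leq\epsilon\}\lesssim\epsilon^2$, and the injectivity radius at $x$ is $\gtrsim\sys(x)^2$.

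For $M\geq1$, let $\cL(M)$ be the set of functions $F:X\to\mathbb C$ with $\|F\|_\infty\leq1$ and $\Lip(F)\leq M$.

The construction involves a large integer $N$. Outside Section \ref{sec:completing}, constants, whether named or implicit, depend only on $\Phi$, $(p_i)$, and $\gamma$. The integer $N$ is chosen after all of them, and every assertion is made for $N$ sufficiently large.

\section{Outline}
Section \ref{sec:encoding} encodes points of $K$ as paths of a walk on $X$, in such a way that bounded paths give badly approximable numbers. In Section \ref{sec:measure} we construct our measures by steering the walk so that it stays in a compact set.

The steering destroys the independence of the digits. After any initial word, the relative measure governing the remaining digits depends on the current lattice. In Section \ref{sec:oscillation} we state Proposition \ref{prop:memory}, which allows us to compare the Fourier transforms of all these relative measures with that of one representative, and we deduce the main Fourier estimate. The theorems are proved in Section \ref{sec:completing}.

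Sections \ref{sec:lattices}--\ref{sec:comparison} contain the deferred proofs. Section \ref{sec:lattices} records the two results from homogeneous dynamics that we use. Section \ref{sec:smoothing} shows that the steered walk reduces the Lipschitz constant of a test function from $M$ to $M^{1/2}$, up to an error that is small in mean. Section \ref{sec:comparison} iterates this to prove Proposition \ref{prop:memory}. Appendix \ref{sec:EK} recalls an estimate of Erd\H{o}s and Kahane.

Several ingredients come from earlier work. The encoding is that of Dani \cite{Dani} and Simmons--Weiss \cite{SW}. Grouping words by their contraction ratio follows \cite{GSSY}. The use of transversality between branches to obtain $L^2$ smoothing is in the spirit of Tsujii \cite{Tsujii}. Relative measures are also compared with representatives, by a different method, in Fraser and Wheeler \cite{FW}. In Section \ref{sec:completing} we adapt the martingale argument of \cite{HS,Hochman}, the renewal argument of \cite{LS}, and the use of Pisot's theorem in \cite{Bremont,VY}.

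\section{Encoding badly approximable points}\label{sec:encoding}
To a word $w$ we attach the matrix $g_w=a(1/r_w)u(d_w)$. Direct multiplication gives
\begin{equation}\label{eq:cocycle}
g_{ww'}=g_{w'}g_w,\qquad u(s)g_w=a(1/r_w)u(\varphi_w(s)).
\end{equation}

\begin{lemma}\label{lem:encoding}
Let $\epsilon>0$, and let $w_1,w_2,\ldots$ be nonempty words such that $r_{w_n}\geq\epsilon$ and $\sys(g_{w_1\cdots w_n}o)\geq\epsilon$ for all $n$. Then $s=\lim_nd_{w_1\cdots w_n}$ lies in a compact subset of $K\cap\Bad$ that depends only on $\Phi$ and $\epsilon$.
\end{lemma}
\begin{proof}
We have $s=\varphi_{w_1\cdots w_n}(s_n)$ with $s_n\in K$. By \eqref{eq:cocycle},
\[a(1/r_{w_1\cdots w_n})u(s)o=u(s_n)g_{w_1\cdots w_n}o.\]
Consecutive values of $1/r_{w_1\cdots w_n}$ have ratio at most $1/\epsilon$. Hence there is an $\epsilon_1\in(0,1)$, depending only on $\Phi$ and $\epsilon$, such that $\sys(a(t)u(s)o)\geq\epsilon_1$ for all $t\geq1$. Let $v\in\Z^2$ with $v_2\geq1$, and take $t=(2v_2/\epsilon_1)^2$. The second coordinate of $a(t)u(s)v$ is $\epsilon_1/2$, so the first has modulus at least $\epsilon_1/2$. This says that $v_2|v_1+sv_2|\geq\epsilon_1^2/4$. These inequalities define a closed subset of $\Bad$.
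\end{proof}

\section{Construction of the measure}\label{sec:measure}
The words of length $N-1$ have at most $N^\ell$ distinct ratios. Choose $L$ so that those of ratio $1/L$ have total probability at least $N^{-\ell}$. Then $\log L$ is comparable to $N$. For $1\leq i\leq\ell$, the \textbf{blocks of type $i$} are the elements of
\[\cA_i=\{w:\ w\text{ has length }N\text{ and }r_w=r_i/L\}.\]
Their total probability $p(\cA_i)$ is at least $p_iN^{-\ell}$. For $w\in\cA_i$ put $q(w)=p_w/p(\cA_i)$. This is unambiguous, since two sets $\cA_i$ are equal or disjoint. We have
\begin{equation}\label{eq:Theta}
2q(w)\leq\Theta p_w,\qquad\text{where}\quad\Theta:=\frac{2N^\ell}{\min_ip_i}=L^{o(1)}\quad\text{as }N\to\infty.
\end{equation}

Fix an arbitrary sequence $\tau=(\tau_n)_{n\geq1}$ of types. All estimates will be uniform in $\tau$. Write $R_n=\prod_{j\leq n}(r_{\tau_j}/L)$, with $R_0=1$. When we consider $k$ consecutive steps $n+1,\ldots,n+k$, we use $w=w_1\cdots w_k$ for a concatenation of blocks $w_j\in\cA_{\tau_{n+j}}$, and we set $q(w)=\prod_jq(w_j)$. All these words have the same ratio, which is at most $L^{-k}$.

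\begin{lemma}\label{lem:nonconc}
For $k$ consecutive steps and any interval $J$,
\[\sum_{w:\,d_w\in J}q(w)\lesssim\Theta^k(|J|+L^{-k})^\gamma.\]
\end{lemma}
\begin{proof}
We have $q(w)\leq\Theta^kp_w$. If $d_w\in J$, then $\varphi_w(K)$ lies in the $O(L^{-k})$-neighborhood of $J$. Now use \eqref{eq:ball} and the identity $\sigma=\sum_wp_w\,\varphi_w\sigma$, where the sum is over all words of length $kN$.
\end{proof}

We will confine the walk to the first of the two compact sets
\[Y=\{\sys\geq L^{-1}\},\qquad Y_0=\{\sys\geq L^{-1/4}\}.\]
Let $\chi(x)=\min(1,\max(0,\log_2(L\sys(x))))$. This function has Lipschitz constant $O(1)$, vanishes off $Y$, and equals $1$ where $\sys\geq2/L$. For $x\in X$ and $w\in\cA_{\tau_n}$, define
\[Z_n(x)=\sum_{w'\in\cA_{\tau_n}}q(w')\chi(g_{w'}x),\qquad\omega_n(x,w)=\frac{\chi(g_wx)}{\max(Z_n(x),1/2)}.\]
Since $\|g_w\|\lesssim L^{1/2}$, on all of $X$ we have
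\begin{equation}\label{eq:omega}
0\leq\omega_n\leq2,\qquad\Lip(\omega_n(\cdot,w))\lesssim L,\qquad\sum_wq(w)\omega_n(x,w)\leq1.
\end{equation}

\begin{lemma}\label{lem:steer}
Put $\delta=L^{-\gamma/3}$. If $x\in Y$, then
\[\sum_wq(w)\omega_n(x,w)=1\qquad\text{and}\qquad\sum_wq(w)|\omega_n(x,w)-1|\leq2\delta.\]
If $x\in Y_0$, then $\omega_n(x,w)=1$ for every $w\in\cA_{\tau_n}$.
\end{lemma}
\begin{proof}
Suppose that $x\in Y$ and $\chi(g_wx)<1$. Then $|g_wv|<2/L$ for some nonzero $v\in x$, so that
\[|v_1+d_wv_2|\lesssim L^{-3/2},\qquad|v_2|\lesssim L^{-1/2}.\]
In particular $|v|\lesssim L^{-1/2}$. Two such vectors in a unimodular lattice are proportional, so the direction of $v$ does not depend on $w$. Since $|v|\geq1/L$, the first inequality forces $|v_2|\gtrsim1/L$, and therefore $|d_w+v_1/v_2|\lesssim L^{-1/2}$. Lemma \ref{lem:nonconc} gives $1-Z_n(x)\lesssim\Theta L^{-\gamma/2}$, so $1-Z_n(x)\leq\delta<1/2$. This proves the first identity. It also gives
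\[\sum_wq(w)|\omega_n(x,w)-1|\leq\sum_wq(w)\big(\omega_n(x,w)-\chi(g_wx)\big)+\sum_wq(w)\big(1-\chi(g_wx)\big)=2(1-Z_n(x))\leq2\delta.\]
If $x\in Y_0$, then $\sys(g_wx)\gtrsim L^{-3/4}$, so $\chi(g_wx)=1$ for every $w$.
\end{proof}

We can now define the \textbf{steered walk} from a point $x_0=x\in Y$. Given $x_{n-1}$, choose $w_n\in\cA_{\tau_n}$ with probability $q(w_n)\omega_n(x_{n-1},w_n)$, and put $x_n=g_{w_n}x_{n-1}$. Since $\chi$ vanishes off $Y$, the walk stays in $Y$. Let $\mu_x^\tau$ be the distribution of
\begin{equation}\label{eq:point}
s=\lim_{n\to\infty}d_{w_1\cdots w_n}=\sum_{n\geq1}R_{n-1}d_{w_n}.
\end{equation}

\begin{lemma}\label{lem:geometry}
The measures $\mu_o^\tau$ are supported on a compact subset of $K\cap\Bad$ that does not depend on $\tau$. For every interval $J$ with $0<|J|<1$,
\[\mu_o^\tau(J)\lesssim\Theta\,|J|^{\gamma-\log\Theta/\log L}.\]
\end{lemma}
\begin{proof}
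The first assertion follows from Lemma \ref{lem:encoding}. For the second, choose $n$ with $L^{-n}\leq|J|<L^{1-n}$. By \eqref{eq:Theta} and \eqref{eq:omega}, the walk begins with a given word $w=w_1\cdots w_n$ with probability at most $\Theta^np_w$, and in that case $s\in\varphi_w(K)$. The sets $\varphi_w(K)$ that meet $J$ lie in an interval $J'$ of length $O(|J|)$. Thus $\mu_o^\tau(J)\leq\Theta^n\sigma(J')\lesssim\Theta^n|J|^\gamma$.
\end{proof}

\section{The oscillation argument}\label{sec:oscillation}
The amount of cancellation available in a block of type $i$ is measured by
\[V_i(\xi)=1-\Big|\sum_{w\in\cA_i}q(w)e(\xi d_w)\Big|^2=\sum_{w,w'\in\cA_i}q(w)q(w')\big(1-\cos2\pi\xi(d_w-d_{w'})\big).\]
Our main estimate says that a fixed proportion of this cancellation survives the steering.

\begin{proposition}\label{prop:fourier}
There are constants $c,C>0$ such that, for all $\tau$, all $x\in Y$, and all $\xi\in\R$,
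\[|\widehat{\mu_x^\tau}(\xi)|\leq C\exp\Big(-c\sum_{n\geq1}V_{\tau_n}(R_{n-1}\xi)\Big).\]
\end{proposition}

Let $z_n(w)$, for $w\in\cA_{\tau_n}$, be arbitrary complex numbers of modulus $1$. All estimates will be uniform in this choice. Let $D_n\in[0,1]$ be the standard deviation of $z_n$ with respect to $q$. For a function $F$ on $X$, define
\[P_nF(x)=\sum_{w\in\cA_{\tau_n}}q(w)\omega_n(x,w)z_n(w)F(g_wx),\qquad Q_nF(x)=P_nF(x)-P_nF(o).\]
We write $P_n^+$ for the operator $P_n$ with $z_n\equiv1$, and $\|F\|_Y=\sup_Y|F|$. The values of $P_nF$ and $Q_nF$ on $Y$ depend only on the values of $F$ on $Y$, and $\|P_nF\|_Y\leq\|F\|_Y$.

We need two facts, which are proved in Sections \ref{sec:lattices} and \ref{sec:comparison} respectively.

\begin{lemma}\label{lem:return}
There is a constant $j_0\in\mathbb N$ such that the steered walk, started at any time from any point of $Y$, lies in $Y_0$ after $j_0$ steps with probability at least $1/2$.
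\end{lemma}

\begin{proposition}\label{prop:memory}
For all $0\leq n<j$, we have $\|Q_{n+1}\cdots Q_j1\|_Y\leq\frac13\,4^{n-j}D_j$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:fourier}]
Take $z_n(w)=e(-\xi R_{n-1}d_w)$, so that $D_n^2=V_{\tau_n}(R_{n-1}\xi)$. Fix $n_*>j_0$, and define $f_{n_*}=1$ and $f_{n-1}=P_nf_n$ for $1\leq n\leq n_*$. By \eqref{eq:point}, $f_0(x)\to\widehat{\mu_x^\tau}(\xi)$ as $n_*\to\infty$. Set
\[S_n=\|f_n\|_Y,\qquad\tilde f_n=f_n-f_n(o),\qquad y_n=S_n^2D_n^2,\qquad B_n=\sum_{n<j\leq n_*}4^{n-j}y_j.\]
Note that $S_0\leq S_1\leq\cdots\leq S_{n_*}=1$.

\paragraph*{Step 1: comparison with the lattice $o$.}
We have $\tilde f_{n-1}=Q_n\tilde f_n+f_n(o)Q_n1$ and $\tilde f_{n_*}=0$. Therefore
\[\tilde f_n=\sum_{n<j\leq n_*}f_j(o)\,Q_{n+1}\cdots Q_j1.\]
Proposition \ref{prop:memory} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:osc}
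\|\tilde f_n\|_Y^2\leq\frac19\Big(\sum_{n<j\leq n_*}4^{n-j}S_jD_j\Big)^2\leq\frac{B_n}{27}.
\end{equation}

\paragraph*{Step 2: cancellation in one block.}
Let $x\in Y_0$. By Lemma \ref{lem:steer}, $f_{n-1}(x)$ is the mean with respect to $q$ of
\[z_n(w)f_n(g_wx)=f_n(o)z_n(w)+z_n(w)\tilde f_n(g_wx).\]
This function of $w$ has modulus at most $S_n$. Its standard deviation is at least
\[|f_n(o)|D_n-\|\tilde f_n\|_Y\geq S_nD_n-2\|\tilde f_n\|_Y.\]
Hence $|f_{n-1}|^2\leq S_n^2-(S_nD_n-2\|\tilde f_n\|_Y)_+^2$ on $Y_0$, while $|f_{n-1}|^2\leq S_n^2$ on all of $Y$. For $n>j_0$, Jensen's inequality gives
\[|f_{n-j_0-1}|^2\leq P^+_{n-j_0}\cdots P^+_{n-1}|f_{n-1}|^2\quad\text{on }Y.\]
Using Lemma \ref{lem:return}, the inequality $(A-B)_+^2\geq A^2/2-B^2$ for $A,B\geq0$, and \eqref{eq:osc}, we obtain
\begin{equation}\label{eq:drop}
S_{n-j_0-1}^2\leq S_n^2-\frac{y_n}4+2\|\tilde f_n\|_Y^2\leq S_n^2-\frac{y_n}4+\frac{B_n}8.
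\end{equation}

\paragraph*{Step 3: iteration.}
For $j_0\leq n\leq n_*$, put $\Lambda_n=S_n^2+S_{n-1}^2+\cdots+S_{n-j_0}^2+B_n/2$. Since $B_{n-1}=(y_n+B_n)/4$, inequality \eqref{eq:drop} shows that, for $n>j_0$,
\[\Lambda_n-\Lambda_{n-1}\geq\Big(\frac{y_n}4-\frac{B_n}8\Big)+\Big(\frac{3B_n}8-\frac{y_n}8\Big)=\frac{y_n}8+\frac{B_n}4\geq\frac{D_n^2}{8(j_0+1)}\Lambda_n.\]
The last step uses $\Lambda_n\leq(j_0+1)S_n^2+B_n/2$ and $D_n\leq1$. As $\Lambda_{n_*}\leq j_0+1$, we conclude that
\[S_0^2\leq\Lambda_{j_0}\leq(j_0+1)\exp\Big(-\frac1{8(j_0+1)}\sum_{j_0<n\leq n_*}D_n^2\Big).\]
Restoring the first $j_0$ terms of the sum costs a constant factor. Let $n_*\to\infty$.
\end{proof}

\section{Completing the argument}\label{sec:completing}
In this section $N$ is large but fixed, and constants may depend on it.

\begin{proof}[Proof of Theorem \ref{thm:homogeneous}]
Choose any positive probability vector. Every $\cA_i$ consists of all words of length $N$, and $R_n=r^{nN}$. Hence
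\[V_i(\xi)=1-\prod_{k=0}^{N-1}\Big|\sum_jp_je(r^k\xi d_j)\Big|^2\geq\frac1N\sum_{k=0}^{N-1}\Big(1-\Big|\sum_jp_je(r^k\xi d_j)\Big|^2\Big)\gtrsim\sum_{k=0}^{N-1}\max_{j,j'}\nt{(d_j-d_{j'})r^k\xi}^2.\]
By Proposition \ref{prop:fourier} and Lemma \ref{lem:geometry}, the measure $\mu=\mu_o^\tau$ satisfies \eqref{eq:homogeneous} and has the required support. Since the $d_j$ are not all equal, the last assertion follows from Lemma \ref{lem:EK}.
\end{proof}

For unequal ratios we choose the types at random. Let $\tau_1,\tau_2,\ldots$ be independent and uniform on $\{1,\ldots,\ell\}$, run the steered walk from $o$, and let $\mu=\E\,\mu_o^\tau$ be the distribution of the resulting point $s$. Lemma \ref{lem:geometry} remains valid for $\mu$. Let $\cF_n$ be the $\sigma$-algebra generated by $\tau_1,w_1,\ldots,\tau_n,w_n$. With $c$ as in Proposition \ref{prop:fourier}, put
\[\Psi(\xi)=\E\exp\Big(-c\sum_{n\geq1}V_{\tau_n}(R_{n-1}\xi)\Big).\]
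This function is even. It is continuous because $V_i(\xi)\lesssim\xi^2$ and $R_n\leq L^{-n}$.

Given $\cF_n$, we have $s=d_{w_1\cdots w_n}+R_ns'$, where $s'$ is produced by the steered walk from $x_n$ with fresh independent types. Proposition \ref{prop:fourier} therefore gives
\begin{equation}\label{eq:conditional}
|\E[e(\xi s)\mid\cF_n]|\leq C\Psi(R_n\xi).
\end{equation}
The same holds when $n$ is a bounded stopping time.

The sequence $\log(1/R_n)$ is a random walk with steps $\log(L/r_i)$. Write $1/L=\prod_ir_i^{\nu_i}$ with $\sum_i\nu_i=N-1$. Then $\sum_i\nu_i\log(L/r_i)=N\log L$, and so
\begin{equation}\label{eq:steps}
N\log r_j\in\sum_i\Z\log(L/r_i)\quad\text{for every }j.
\end{equation}

\begin{lemma}\label{lem:mean}
For each fixed $B>1$, we have $\int_{T/B}^T\Psi(\xi)\,d\xi/\xi\to0$ as $T\to\infty$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:nonconc}, each $\cA_i$ contains two words with different $d_w$. Hence $cV_i(\xi)\geq c'(1-\cos2\pi\lambda_i\xi)$ for some $c',\lambda_i>0$. Fix $\tau$ and an integer $k$. The positive numbers $\lambda_{\tau_n}R_{n-1}$ tend to zero, so we may select $k$ distinct ones. The sum of the corresponding $k$ cosines has mean square $k/2+o(1)$ on $[0,T]$. It therefore exceeds $k/2$ on a proportion at most $2/k+o(1)$ of this interval. It follows that
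\[\limsup_{T\to\infty}\frac1T\int_0^T\exp\Big(-c\sum_nV_{\tau_n}(R_{n-1}\xi)\Big)d\xi\leq\frac2k+e^{-c'k/2}.\]
Since $k$ is arbitrary, dominated convergence gives $T^{-1}\int_0^T\Psi\to0$, which implies the lemma.
\end{proof}

\begin{proposition}\label{prop:normal}
If $b$ is nonresonant for $\Phi$, then $\mu$-almost every number is normal to base $b$.
\end{proposition}
\begin{proof}
We use twice the following standard fact. If uniformly bounded random variables $\zeta_k$ satisfy $\E|\sum_{k\leq T}\zeta_k|^2=O(T)$, then their averages tend to zero almost surely. Indeed, the Borel--Cantelli lemma gives this along the squares, and boundedness fills the gaps.

Let $\theta_n$ be the fractional part of $\log_bR_n$. By \eqref{eq:steps}, some $\log_b(L/r_i)$ is irrational. So $\E\,e(h\log_bR_1)\neq1$ for each integer $h\neq0$, and summing geometric series gives $\E|\sum_{n\leq T}e(h\theta_n)|^2=O_h(T)$. By Weyl's criterion, $(\theta_n)$ is almost surely uniformly distributed in $[0,1)$.

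Now fix positive integers $h$ and $l$. For $k\geq l$, let $n(k)$ be the least $n$ with $b^kR_n<b^l$. These are bounded stopping times, nondecreasing in $k$. There is an integer $B$, independent of $h$, $k$, and $l$, such that
\[n(k)\leq Bk,\qquad b^{l-B}\leq b^kR_{n(k)}<b^l.\]
Put $\zeta_k=e(hb^ks)-\E[e(hb^ks)\mid\cF_{n(k)}]$. If $k'>k$, then $\cF_{n(k')}$ determines $s$ up to $O(b^{l-k'})$, and so determines $\zeta_k$ up to $O(hb^{l+k-k'})$. Since $\E[\zeta_{k'}\mid\cF_{n(k')}]=0$, we get $|\E\,\zeta_k\overline{\zeta_{k'}}|\lesssim hb^{l+k-k'}$. The averages of the $\zeta_k$ thus tend to zero almost surely.

Write $b^kR_{n(k)}=b^{j+\theta_{n(k)}}$, where $j$ is an integer with $l-B\leq j<l$. The pair $(n(k),j)$ determines $k$. By \eqref{eq:conditional}, almost surely
\[\limsup_{T\to\infty}\Big|\frac1T\sum_{k\leq T}e(hb^ks)\Big|\leq\limsup_{T\to\infty}\frac CT\sum_{n\leq BT}\ \sum_{j=l-B}^{l-1}\Psi(hb^{j+\theta_n})=CB\int_{l-B}^l\Psi(hb^y)\,dy.\]
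The right side tends to zero as $l\to\infty$, by Lemma \ref{lem:mean}. Weyl's criterion completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:cantor} and \ref{thm:normal}]
Here $\Phi$ may have negative ratios. Let $0<\gamma<\gamma'<\dim_HK$. We construct an IFS $\Phi'$ with positive ratios, consisting of compositions of the $\varphi_i$ and containing every $\varphi_i\circ\varphi_i$, which has a self-similar measure satisfying \eqref{eq:ball}.

Put $r_*=\min_i|r_i|$ and $\Delta=\operatorname{diam}K$. For small $t$, the set $K$ contains at least $t^{-\gamma'}$ points that are $3\Delta t$-separated. For each of them, choose a word $v$ such that the point lies in $\varphi_v(K)$ and $r_*t<|r_v|\leq t$. If $r_v<0$, append a letter of negative ratio. The resulting sets $\varphi_v(K)$ are at mutual distance at least $\Delta t$, and $r_v\geq r_*^2t$. Let $\Phi'$ consist of these maps and the maps $\varphi_i\circ\varphi_i$. Give the latter total weight $r_*^2/2$, and divide the remaining weight equally among the former.

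Let $\sigma$ be the resulting self-similar measure, and put $f(y)=y^{-\gamma}\sup_{|J|=y}\sigma(J)$. Let $r'<1$ be the largest ratio in $\Phi'$. An interval of length $y<\Delta t$ meets at most one of the separated sets $\varphi_v(K)$. So self-similarity gives, for $t$ small enough,
\[f(y)\leq\Big(t^{\gamma'}(r_*^2t)^{-\gamma}+\tfrac12r_*^{2-2\gamma}\Big)\sup_{y'\geq y/r'}f(y')\leq\sup_{y'\geq y/r'}f(y').\]
By induction on the scale, $f\leq(\Delta t)^{-\gamma}$ everywhere. This proves \eqref{eq:ball}. In particular, the maps in $\Phi'$ have no common fixed point.

The self-similar set of $\Phi'$ lies in $K$, and every base that is nonresonant for $\Phi$ is nonresonant for $\Phi'$. Construct $\mu$ from $\Phi'$. By Lemma \ref{lem:geometry} and Proposition \ref{prop:normal}, the set in Theorem \ref{thm:normal} has full $\mu$-measure. By the mass distribution principle, its dimension is at least $\gamma-\log\Theta/\log L$. Letting $N\to\infty$ and then $\gamma\to\dim_HK$ proves Theorem \ref{thm:normal}. Theorem \ref{thm:cantor} follows because $\log3/\log b$ is rational only when $b$ is a power of $3$.
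\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rajchman}]
Assume that $\Phi$ is not of Pisot type.

\paragraph*{Case 1: some $\log r_i/\log r_j$ is irrational.}
By \eqref{eq:steps}, the random walk $\log(1/R_n)$ is nonarithmetic. Fix $T$, and let $n$ be the first time at which $|\xi|R_n<T$. By the renewal theorem \cite[Chapter XI]{Feller}, the overshoot $\log(T/(|\xi|R_n))$ converges in distribution as $|\xi|\to\infty$. The limit does not depend on $T$ and has a bounded density on $[0,\log B]$, where $B=\max_iL/r_i$. Taking expectations in \eqref{eq:conditional} gives
\[\limsup_{|\xi|\to\infty}|\hat\mu(\xi)|\lesssim\int_{T/B}^T\Psi(y)\frac{dy}y.\]
Letting $T\to\infty$ and applying Lemma \ref{lem:mean}, we see that $\mu$ is Rajchman.

\paragraph*{Case 2: $r_i=\theta^{-n_i}$, where the positive integers $n_i$ have greatest common divisor $1$.}
Choose a prime $k$ so large that every $k-n_i-n_j$ is a nonnegative integer combination of $n_1,\ldots,n_\ell$. If $\theta$ is algebraic, we also require that distinct conjugates of $\theta$ have distinct $k$-th powers. This excludes only finitely many primes.

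Let $\Phi'$ consist of all $\varphi_w$ with $r_w=\theta^{-k}$, and let $y_i$ be the fixed point of $\varphi_i$. For any $i,j$, there is a word $v$ such that $\varphi_{ijv}$ and $\varphi_{jiv}$ belong to $\Phi'$, and
\begin{equation}\label{eq:commutator}
d_{ijv}-d_{jiv}=(1-r_i)(1-r_j)(y_i-y_j).
\end{equation}
So $\Phi'$ has no common fixed point, and Theorem \ref{thm:homogeneous} applies to it.

Suppose that the measure it provides is not Rajchman. Then the sum in \eqref{eq:homogeneous} is bounded along a sequence $\xi_l\to+\infty$. Write $\xi_l=\lambda_l\theta^{km_l}$ with $m_l\in\Z$ and $1\leq\lambda_l<\theta^k$, and pass to a subsequence on which $\lambda_l\to\lambda$. Fatou's lemma gives
\[\sum_{n\geq0}\nt{\lambda d\,\theta^{kn}}^2<\infty\]
for each difference $d$ in \eqref{eq:commutator}. For $d\neq0$, Pisot's theorem \cite[Theorem 2.1]{Bugeaud} states that this forces $\theta^k$ to be a Pisot number and $\lambda d$ to lie in $\Q(\theta^k)$. Thus $\theta$ is an algebraic integer. If $\theta'\neq\theta$ is a conjugate of $\theta$, then $(\theta')^k\neq\theta^k$ is a conjugate of $\theta^k$, so $|\theta'|<1$. Hence $\theta$ is a Pisot number. By \eqref{eq:commutator}, the change of variable $s\mapsto\lambda(s-y_1)$ moves all the fixed points, and hence all the translations, into $\Q(\theta)$. This contradicts our assumption.

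\medskip
Finally, let $K$ be Lebesgue-null. If $K$ is a set of uniqueness, then so is its subset $K\cap\Bad$. If it is not, then $\Phi$ is not of Pisot type by the theorem of Varj\'u and Yu quoted in the introduction. In that case $K\cap\Bad$ contains the support of a Rajchman measure, and so is not a set of uniqueness.
\end{proof}

\section{Lemmas on the space of lattices}\label{sec:lattices}
We use two known results. The first is the effective equidistribution theorem of B\'enard, He, and Zhang.

\begin{theorem}[{\cite[Theorem C]{BHZ}}]\label{thm:BHZ}
There is a $c>0$ such that, for all $F\in\cL(M)$, $x\in X$, and $n\geq1$,
\[\Big|\sum_{w\text{ of length }n}p_wF(g_wx)-\int F\,dm\Big|\lesssim M\sys(x)^{-2}e^{-cn}.\]
\end{theorem}
The hypotheses in \cite{BHZ} are that the matrices $g_i$ are not simultaneously diagonalizable and that they expand the first basis vector on average. They hold because the $\varphi_i$ are contractions without a common fixed point. The theorem is stated there for smooth functions, in terms of the $C^1$ norm and the injectivity radius. The form above follows by mollification.

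The second result is the polynomial mixing of the horocycle flow \cite{Ratner}: there is a $c_1>0$ such that, if $F\in\cL(M)$ and $\int F\,dm=0$, then
\begin{equation}\label{eq:mixing}
\Big|\int F(u(t)x)\overline{F(x)}\,dm(x)\Big|\lesssim M^2|t|^{-c_1}\qquad(|t|\geq1).
\end{equation}

The steered walk does not equidistribute, but it inherits an upper bound from Theorem \ref{thm:BHZ}.

\begin{lemma}\label{lem:transfer}
There is a $c_0>0$ such that, for all $F\in\cL(M)$, $n\geq0$, and $j\geq1$,
\[\|P_{n+1}\cdots P_{n+j}F\|_Y\lesssim\Theta^j\big(\|F\|_1+ML^{2-c_0j}\big).\]
\end{lemma}
\begin{proof}
By \eqref{eq:Theta} and \eqref{eq:omega}, we have $|P_{n+1}\cdots P_{n+j}F(x)|\leq\Theta^j\sum_wp_w|F(g_wx)|$, where the sum is over all words of length $jN$. Apply Theorem \ref{thm:BHZ} to $|F|$, using $\sys(x)\geq1/L$ and $N\gtrsim\log L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:return}]
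Choose $F:X\to[0,1]$ with Lipschitz constant $O(1)$ that equals $1$ off $Y_0$ and vanishes where $\sys\geq2L^{-1/4}$. Then $\|F\|_1\lesssim L^{-1/2}$. Take $j_0=\lceil3/c_0\rceil$. By Lemma \ref{lem:transfer} with $z_n\equiv1$, the probability of lying outside $Y_0$ after $j_0$ steps is $O(\Theta^{j_0}L^{-1/2})$, which is less than $1/2$.
\end{proof}

\section{The smoothing argument}\label{sec:smoothing}
For $s\in I$, consider the one-parameter group $n_s(t)=u(-s)\bar u(t)u(s)$. From \eqref{eq:cocycle} and the relation $a(1/r)\bar u(t)=\bar u(rt)a(1/r)$, we obtain
\begin{equation}\label{eq:stable}
g_w\,n_{\varphi_w(s)}(t)=n_s(r_wt)\,g_w.
\end{equation}
Thus each branch $w$ of the walk contracts the orbits of $n_{d_w}$, and its contribution varies slowly along these orbits. Different branches usually contract different directions. We will show that the sum over all branches therefore varies slowly, in mean, in every direction.

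\begin{lemma}\label{lem:opposite}
Let $\pi$ be a unitary representation of $\SL_2(\R)$, and let $0<h\leq1$. Let $U$ and $\bar U$ be the averages of $\pi(u(t))$ and $\pi(\bar u(t))$ over $t\in[-h,h]$. If $\|g-\mathrm{Id}\|\leq\epsilon$, then
\[\|U(\pi(g)-1)\bar U\|^2\lesssim\epsilon^{1/2}/h,\]
with an absolute implicit constant.
\end{lemma}
\begin{proof}
We may assume that $\epsilon$ is small. The operators $U$ and $\bar U$ are self-adjoint contractions, so the left side is the norm of
\[\sum_{i,j\in\{0,1\}}(-1)^{i+j}\,U\pi(g^i)\bar U^2\pi(g^{-j})U.\]
It suffices to show that each of the four operators $U\pi(g^i)\bar U^2\pi(g^{-j})U$ is within $O(\epsilon^{1/2}/h)$ of $U\bar U^2U$.

We have $\bar U^2=\int\pi(\bar u(t))f(t)\,dt$, where $f$ is the triangular probability density on $[-2h,2h]$. For $t$ in this interval, the diagonal entries $A,D$ of $g^i\bar u(t)g^{-j}$ are $1+O(\epsilon)$. Its lower left entry is $t'=\lambda t+\lambda'$, where $\lambda=1+O(\epsilon)$ and $\lambda'=O(\epsilon)$ do not depend on $t$. If $|t|\geq\epsilon^{1/2}$, then $|t'|\gtrsim\epsilon^{1/2}$, and comparing entries gives
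\[g^i\bar u(t)g^{-j}=u\Big(\frac{A-1}{t'}\Big)\,\bar u(t')\,u\Big(\frac{D-1}{t'}\Big).\]
The two outer arguments are $O(\epsilon^{1/2})$. Since $\pi(u(y))$ commutes with $U$ and $\|U\pi(u(y))-U\|\leq|y|/h$, the outer factors can be removed at a cost of $O(\epsilon^{1/2}/h)$. The range $|t|<\epsilon^{1/2}$ has mass at most $\epsilon^{1/2}/h$. Therefore
\[U\pi(g^i)\bar U^2\pi(g^{-j})U=\int U\pi(\bar u(\lambda t+\lambda'))U\,f(t)\,dt+O(\epsilon^{1/2}/h).\]
The substitution $t'=\lambda t+\lambda'$ changes the density $f$ by $O(\epsilon/h)$ in $L^1(\R)$, which finishes the proof.
\end{proof}

From now on, $\pi$ is the representation $\pi(g)F(x)=F(g^{-1}x)$ on $L^2(X)$. For small $h>0$, let $\Pi_s$ be the average of $\pi(n_s(t))$ over $t\in[-h,h]$.

\begin{lemma}\label{lem:transversal}
If $s,s'\in I$, $|s-s'|\geq h$, and $\|g-\mathrm{Id}\|\leq h^9$, then $\|\Pi_{s'}(\pi(g)-1)\Pi_s\|\lesssim h$.
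\end{lemma}
\begin{proof}
Put $e_s=(-s,1)^T$. Then $n_s(t)v=v+t\det(v,e_s)e_s$ and $\det(e_{s'},e_s)=s-s'$. In the basis $(e_{s'},e_s)$, the matrix $n_s(t)$ becomes $\bar u((s-s')t)$, the matrix $n_{s'}(t)$ becomes $u((s'-s)t)$, and $g$ becomes a matrix within $O(h^8)$ of the identity. This change of basis is an automorphism of $\SL_2(\R)$. We may therefore apply Lemma \ref{lem:opposite} with $\epsilon=O(h^8)$ and with $h|s-s'|\in[h^2,1]$ in place of $h$. The square of the norm is $O(h^4/h^2)$.
\end{proof}

We arrange test functions in levels. Let $\cL_0$ be the set of constant functions of modulus at most $1$. For $i\geq1$, put
\[M_i=L^{20\cdot2^i},\qquad\cL_i=\cL(M_i).\]

\begin{lemma}[Smoothing lemma]\label{lem:smoothing}
Put $\kappa=\gamma/160$. There are integers $1\leq k_i\lesssim2^i$, independent of $N$, with the following property. If $i\geq1$, $F\in\cL_i$, and $n\geq0$, then
\[P_{n+1}\cdots P_{n+k_i}F=G+E,\qquad\text{where}\quad G\in\cL_{i-1}\quad\text{and}\quad\|E\|_1\leq M_i^{-\kappa}.\]
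\end{lemma}
\begin{proof}
After shifting the sequences $(\tau_n)$ and $(z_n)$, we may take $n=0$. Write $k=k_i$ and $H=P_1\cdots P_kF$. For $w=w_1\cdots w_k$, put $z(w)=\prod_jz_j(w_j)$.

\paragraph*{Case 1: $i=1$.}
Fix a constant $k$ with $c_1k/2\geq83$ and $\gamma k/2\geq3$. Let
\[H_0(x)=\sum_wq(w)z(w)F(g_wx).\]
Replace the weights $\omega_k,\omega_{k-1},\ldots,\omega_1$ by $1$, in that order. Lemma \ref{lem:steer} then gives $|H-H_0|\leq2k\delta$ on $Y$. Since $m(X\setminus Y)\lesssim L^{-2}$, we have $\|H-H_0\|_1\lesssim\delta$.

Let $G$ be the constant $(\int F\,dm)\sum_wq(w)z(w)$, and put $F_0=F-\int F\,dm$. All the words have the same ratio, so $g_wg_{w'}^{-1}=u((d_w-d_{w'})/r_w)$. By the invariance of $m$,
\[\|H_0-G\|_2^2\leq\sum_{w,w'}q(w)q(w')\Big|\int F_0\Big(u\Big(\frac{d_w-d_{w'}}{r_w}\Big)x\Big)\overline{F_0(x)}\,dm(x)\Big|.\]
By Lemma \ref{lem:nonconc}, the pairs with $|d_w-d_{w'}|\leq L^{-k/2}$ contribute $O(\Theta^kL^{-\gamma k/2})$. By \eqref{eq:mixing}, the others contribute $O(L^{80-c_1k/2})$. Hence $\|H_0-G\|_2\leq1/L$. Altogether $\|H-G\|_1\lesssim L^{-\gamma/3}$, and so $\|H-G\|_1\leq L^{-\gamma/4}=M_1^{-\kappa}$.

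\paragraph*{Case 2: $i\geq2$.}
Put $M=M_i$, $k=20\cdot2^i$, and $h=M^{-1/20}$. Then $L^k=M$ and $L^{-k}\leq h\leq L^{-4}$. We have $H=\sum_wq(w)F_w$, where
\[F_w(x)=z(w)F(g_wx)\prod_{j=1}^k\omega_j(g_{w_1\cdots w_{j-1}}x,w_j),\qquad\|F_w\|_\infty\leq2^k.\]
Replace $x$ by $n_{d_w}(t)x$, where $|t|\leq h$. We have $d_w=\varphi_{w_1\cdots w_j}(s_j)$ with $s_j=d_{w_{j+1}\cdots w_k}\in I$. So \eqref{eq:stable} shows that the point $g_{w_1\cdots w_j}x$ moves by a distance $O(L^{-j}h)$, for $0\leq j\leq k$. By \eqref{eq:omega}, the value of $F_w$ changes by at most a constant times
\[2^k\Big(ML^{-k}h+\sum_{j\geq0}L\cdot L^{-j}h\Big)\lesssim2^kLh\leq2^kh^{3/4}.\]
Thus the function $H_1=\sum_wq(w)\Pi_{d_w}F_w$ satisfies $\|H-H_1\|_\infty\lesssim2^kh^{3/4}$.

Now let $\|g-\mathrm{Id}\|\leq h^9$. Since $\pi(g)$ is unitary and each $\Pi_s$ is self-adjoint,
\[\|\pi(g)H_1-H_1\|_2^2=2\operatorname{Re}\langle(1-\pi(g))H_1,H_1\rangle\leq2\cdot4^k\sum_{w,w'}q(w)q(w')\,\|\Pi_{d_{w'}}(\pi(g)-1)\Pi_{d_w}\|.\]
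Apply Lemma \ref{lem:transversal} when $|d_w-d_{w'}|\geq h$, and Lemma \ref{lem:nonconc} to the remaining pairs. The sum is $O(h+\Theta^kh^\gamma)$. Consequently
\[\|\pi(g)H-H\|_2\lesssim(2\Theta)^kh^{\gamma/2}=M^{\log(2\Theta)/\log L-\gamma/40}.\]
By \eqref{eq:Theta}, the left side is at most $M^{-\kappa}$ for large $N$, uniformly in $i$.

Choose a smooth probability density $\vartheta$ on $\SL_2(\R)$, supported where $\|g-\mathrm{Id}\|\leq h^9$, whose first derivatives have $L^1$ norm $O(h^{-9})$. Put $G=\int\vartheta(g)\,\pi(g)H\,dg$. Since $\|H\|_\infty\leq1$, we have $\|G\|_\infty\leq1$ and $\Lip(G)\lesssim h^{-9}=M^{9/20}$. So $G\in\cL(M^{1/2})=\cL_{i-1}$. Finally, $\|H-G\|_1\leq\|H-G\|_2\leq M^{-\kappa}$.
\end{proof}

\section{Comparison of the relative measures}\label{sec:comparison}
It remains to prove Proposition \ref{prop:memory}. We begin with two observations. First, \eqref{eq:omega} gives $\Lip(P_nF)\lesssim LM$ for $F\in\cL(M)$, so
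\begin{equation}\label{eq:lipgrowth}
P_n\cL(M)\subset\cL(L^2M).
\end{equation}
Second, suppose that $\|F\|_Y\leq\eta$ and $\Lip(F)\leq\eta M$ for some $\eta>0$. Then $F$ agrees on $Y$ with $\eta F'$ for some $F'\in\cL(M)$. To see this, compose $F/\eta$ with the nearest-point projection onto the closed unit disc. We refer to this as \textbf{truncation}.

The error in the smoothing lemma is small only in mean. After further steps it becomes small everywhere on $Y$, at the cost of moving up a bounded number of levels.

\begin{lemma}\label{lem:error}
There are a constant $i_0\in\mathbb N$ and integers $1\leq l_i\lesssim2^i$ with the following property. Let $E$ be an error term obtained from Lemma \ref{lem:smoothing} at level $i$. For every $n\geq0$ there is an $F'\in\cL_{i+i_0}$ such that
\[P_{n+1}\cdots P_{n+l_i}E=M_i^{-\kappa/2}F'\quad\text{on }Y.\]
\end{lemma}
\begin{proof}
By \eqref{eq:lipgrowth}, $E/2\in\cL(L^{2k_i}M_i)$. Take $l_i=C_12^i$, where the integer constant $C_1$ is so large that $L^{2k_i}M_iL^{2-c_0l_i}\leq M_i^{-\kappa}$ for all $i\geq1$. Lemma \ref{lem:transfer} gives
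\[\|P_{n+1}\cdots P_{n+l_i}E\|_Y\lesssim\Theta^{l_i}M_i^{-\kappa}.\]
By \eqref{eq:Theta}, the left side is at most $M_i^{-\kappa/2}$ for large $N$, uniformly in $i$. The Lipschitz constant of this function is at most $2L^{2(k_i+l_i)}M_i$. This is at most $M_i^{-\kappa/2}M_{i+i_0}$ for a suitable constant $i_0$. Now truncate.
\end{proof}

At the lowest level, the gain comes from the rarity of the steering.

\begin{lemma}\label{lem:constants}
For each $n$ there is an $F'\in\cL_1$ such that $Q_n1=3\delta^{1/2}D_nF'$ on $Y$.
\end{lemma}
\begin{proof}
Let $\zeta=\sum_wq(w)z_n(w)$, and put
\[F(x)=\sum_wq(w)\big(\omega_n(x,w)-1\big)\big(z_n(w)-\zeta\big).\]
By Lemma \ref{lem:steer}, $P_n1=\zeta+F$ on $Y$, and so $Q_n1=F-F(o)$ there. Since $|\omega_n-1|\leq1$, the same lemma and the Cauchy--Schwarz inequality give $\|F\|_Y\leq(2\delta)^{1/2}D_n$. By \eqref{eq:omega}, $\Lip(F)\lesssim LD_n$. If $D_n=0$, take $F'=0$. Otherwise truncate $F-F(o)$ with $\eta=3\delta^{1/2}D_n$.
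\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:memory}]
Put
\[\alpha=\min\big(\kappa2^{-i_0-1},\gamma/480\big),\qquad W_0=1,\qquad W_i=M_i^\alpha\quad(i\geq1),\qquad t_i=k_i+l_i.\]
Recall that $t_i\lesssim2^i$ and $W_i=L^{20\alpha2^i}$. For large $N$ and all $i\geq1$, we have
\begin{equation}\label{eq:weights}
W_{i-1}\leq W_i^{1/2},\qquad M_i^{-\kappa/2}W_{i+i_0}\leq1,\qquad4^{t_i}(2t_i+2)\leq W_i^{1/2},\qquad12\delta^{1/2}W_1\leq\tfrac13.
\end{equation}
We will prove by induction on $n$, for all $i\geq0$ at once, that
\begin{equation}\label{eq:induction}
\|Q_1\cdots Q_nF\|_Y\leq4^{-n}W_i\qquad\text{for all }F\in\cL_i.
\end{equation}
This is clear for $n=0$. Let $n\geq1$, and assume it for all smaller values. Repeated use of the definition of $Q_j$ gives, for bounded $F$ and $1\leq k\leq n$,
\begin{equation}\label{eq:expand}
Q_1\cdots Q_nF=Q_1\cdots Q_{n-k}\,(P_{n-k+1}\cdots P_nF)-\sum_{j=1}^k\beta_j\,Q_1\cdots Q_{n-j}1,
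\end{equation}
where $\beta_j=(P_{n-j+1}\cdots P_nF)(o)$ satisfies $|\beta_j|\leq\|F\|_\infty$.

\paragraph*{Case 1: $i=0$.}
By Lemma \ref{lem:constants}, the inductive assumption, and \eqref{eq:weights},
\begin{equation}\label{eq:levelzero}
\|Q_1\cdots Q_n1\|_Y\leq3\delta^{1/2}D_n\cdot4^{1-n}W_1\leq\tfrac13\,4^{-n}D_n.
\end{equation}
This is stronger than \eqref{eq:induction}.

\paragraph*{Case 2: $i\geq1$ and $n<t_i$.}
Take $k=n$ in \eqref{eq:expand}. The inductive assumption gives $\|Q_1\cdots Q_nF\|_Y\leq1+n$, which is at most $4^{-t_i}W_i\leq4^{-n}W_i$ by \eqref{eq:weights}.

\paragraph*{Case 3: $i\geq1$ and $n\geq t_i$.}
Take $k=k_i$ in \eqref{eq:expand}, and use Lemma \ref{lem:smoothing} to write $P_{n-k_i+1}\cdots P_nF=G+E$. Apply \eqref{eq:expand} again, to $Q_1\cdots Q_{n-k_i}E$ and with $l_i$ steps, and then use Lemma \ref{lem:error}. Since $\|E\|_\infty\leq2$, on $Y$ we obtain
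\[Q_1\cdots Q_nF=Q_1\cdots Q_{n-k_i}G+M_i^{-\kappa/2}\,Q_1\cdots Q_{n-t_i}F'-\sum_{j=1}^{t_i}\beta_j'\,Q_1\cdots Q_{n-j}1,\]
where $G\in\cL_{i-1}$, $F'\in\cL_{i+i_0}$, and $|\beta_j'|\leq2$. The inductive assumption and \eqref{eq:weights} give
\[\|Q_1\cdots Q_nF\|_Y\leq4^{t_i-n}\big(W_{i-1}+M_i^{-\kappa/2}W_{i+i_0}+2t_i\big)\leq4^{t_i-n}(2t_i+2)W_i^{1/2}\leq4^{-n}W_i.\]

This completes the induction, so \eqref{eq:levelzero} holds for every $n\geq1$. The sequences $(\tau_n)$ and $(z_n)$ were arbitrary. Applying \eqref{eq:levelzero} to their shifts proves the proposition.
\end{proof}

\appendix
\section{Appendix: The estimate of Erd\H{o}s and Kahane}\label{sec:EK}
The following lemma is the classical Erd\H{o}s--Kahane argument; see \cite[Section 6]{PSS}. We recall the proof because the result is usually stated for Bernoulli convolutions.

\begin{lemma}\label{lem:EK}
There is a set $\mathcal E\subset(0,1)$ of Hausdorff dimension zero such that, for each $r\in(0,1)\setminus\mathcal E$, there is a $c>0$ with $\sum_{n\geq0}\nt{r^n\xi}^2\geq c\log|\xi|$ for all large $|\xi|$.
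\end{lemma}
\begin{proof}
Fix $1<A<B$. In this proof, constants depend on $A$ and $B$. For $\eta>0$, let $\mathcal E_\eta$ be the set of $\theta\in[A,B]$ such that, for infinitely many $k$, there is a $\lambda\in[1,B]$ with
\begin{equation}\label{eq:EK}
\sum_{n=0}^k\nt{\lambda\theta^n}^2\leq\eta k.
\end{equation}
Writing $|\xi|=\lambda\theta^k$, we see that the conclusion holds for $r=1/\theta$ whenever $\theta\in[A,B]\setminus\mathcal E_\eta$ for some $\eta$. It therefore suffices to prove that $\dim_H\mathcal E_\eta\to0$ as $\eta\to0$.

Write $\lambda\theta^n=a_n+\epsilon_n$, with $a_n\in\Z$ and $|\epsilon_n|\leq1/2$. Then
\[\Big|\theta-\frac{a_{n+1}}{a_n}\Big|\lesssim A^{-n},\qquad\Big|a_{n+2}-\frac{a_{n+1}^2}{a_n}\Big|\lesssim|\epsilon_n|+|\epsilon_{n+1}|+|\epsilon_{n+2}|.\]
So $a_n$ and $a_{n+1}$ leave $O(1)$ possibilities for $a_{n+2}$, and only one if all three errors are below a suitable constant. Under \eqref{eq:EK}, this last condition fails for $O(\eta k)$ indices $n\leq k-2$. Counting the possible sets of such indices, we find $O(e^{\eta'k})$ possible sequences $(a_0,\ldots,a_k)$, where $\eta'\to0$ as $\eta\to0$. Each sequence confines $\theta$ to an interval of length $O(A^{-k})$. Hence $\dim_H\mathcal E_\eta\leq\eta'/\log A$.
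\end{proof}

\end{document}
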